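\documentclass{amsart}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\tq}{\mathtt{q}}
\newcommand{\tT}{\mathtt{T}}
\newcommand{\tB}{\mathtt{B}}
\newcommand{\tD}{\mathtt{D}}
\newcommand{\tG}{\mathtt{G}}
\newcommand{\tA}{\mathtt{A}}
\newcommand{\td}{\mathtt{d}}
\newcommand{\ttt}{\mathtt{t}}
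\newcommand{\bral}{[\![}
\newcommand{\brar}{]\!]}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Sobolev instability on every rectangular torus]{Sobolev instability in the cubic NLS equation with convolution potentials on every rectangular torus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the equilibrium $u=0$ of the defocusing cubic NLS equation with a convolution potential is strongly unstable in $H^s$, for every $s>1$, on every two dimensional rectangular torus, and for every potential in $H^{s_0}$, $s_0>0$, with real Fourier coefficients. That is, there are smooth solutions whose $H^s$ norm goes from arbitrarily small to arbitrarily large. This was known for a set of tori of measure zero and for $s_0>2s$. The resonances which the torus and the potential destroy are restored by the nonlinear frequency shifts of a small background solution.
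\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We study the defocusing cubic nonlinear Schr\"odinger equation
\begin{equation}\label{NLS}
-\ii\partial_t u=-\Delta u+W*u+|u|^2u,\qquad x\in\T^2_{(1,\omega)}:=\R/2\pi\Z\times\R/2\pi\omega^{-1}\Z,
\end{equation}
where $\omega>0$ and $W$ has real Fourier coefficients. Mass and energy keep small solutions small in $H^1$. We ask whether they also stay small in $H^s$ for $s>1$.

Bourgain \cite{Bou} put the growth of such norms on his list of problems on Hamiltonian PDEs. On the square torus, Colliander, Keel, Staffilani, Takaoka and Tao showed that the answer to our question is negative.

\begin{theorem}[\cite{CKSTT}]\label{thm:CKSTT}
Let $\omega=1$, $W=0$, $s>1$. For all $\mu,\cK>0$ there are a solution of \eqref{NLS} and $T>0$ such that
\begin{equation}\label{strong}
\|u(0)\|_{H^s}\le\mu,\qquad \|u(T)\|_{H^s}\ge\cK.
\end{equation}
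\end{theorem}

Guardia and Kaloshin \cite{GK} estimated the time $T$. Recently Chen \cite{Chen}, again for $\omega=1$ and $W=0$, constructed solutions with small data whose $H^s$ norm tends to infinity.

The proof of Theorem \ref{thm:CKSTT} uses many exact four-wave resonances. A potential destroys them, and so does an irrational $\omega^2$, which leaves only the rectangles parallel to the axes (Staffilani and Wilson \cite{SW}). The following is known in these cases.
\begin{itemize}
\item Guardia \cite{Gua} proved \eqref{strong} for $\omega=1$ and $W\in H^{s_0}$ with $s_0>70s/17$.
\item Giuliani and Guardia \cite{GG} proved \eqref{strong} for $W=0$ and for $\omega$ in a set of very well approximable numbers, of Hausdorff dimension $(1+s)^{-1}$.
\item Giuliani \cite{Giu} proved \eqref{strong} for the same $\omega$, and for rational $\omega$, when $W\in H^{s_0}$ with $s_0>2s$.
\end{itemize}
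For almost every $\omega$, the papers \cite{GG,Giu} give growth by any prescribed factor, but from data which are not small in $H^s$.

These restrictions have a common source. A wave of frequency $N$ which is small in $H^s$ has amplitude at most $N^{-s}$. Four such waves interact at the rate $N^{-2s}$, so they must be resonant up to $N^{-2s}$. But the potential moves the linear frequencies by up to $N^{-s_0}$. Moreover, if $\omega^2$ is badly approximable, the nonzero four-wave combinations of eigenvalues of $-\Delta$ have size at least of order $N^{-2}$.

In this paper we remove both restrictions. A wave at a frequency $n_j$ absorbs a shorter, almost orthogonal wave $d_j$ and moves to $n_{j+1}\approx n_j+d_j$. The fourth vertex of the rectangle is supplied by a \emph{background} of much lower frequency and much larger amplitude. We adjust the actions of the background so that each step is exactly resonant.

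The idea of coupling the sides of a right triangle through a harmonic of a one dimensional solution with tuned actions, one harmonic for each triangle, is due to Chen \cite{Chen}. He relies on the complete integrability of the one dimensional equation and on the exact resonances of the square torus. Both are lost here. We use instead a Birkhoff normal form of high order (see \cite{BG}) around generically placed modes (in the spirit of \cite{PP}), and the anisotropic dilation of the lattice from \cite{GG,Giu}. The main new point is how to bring the mismatch, which may be of order one, within the very short range over which a small background can be tuned. For $\omega^2\notin\Q$ we use Weyl's equidistribution theorem. For $\omega^2\in\Q$ we use Pell's equation, and we let the background act as a potential on auxiliary modes.

\subsection{Main result}
We write $u=\sum_{n=(j,k)\in\Z^2}u_ne^{\ii(jx_1+\omega kx_2)}$ and $\|u\|_{H^s}^2=\sum\langle n\rangle^{2s}|u_n|^2$. Convolution is normalized by $(W*u)_n=W_nu_n$.

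\begin{theorem}\label{thm:main}
Let $\omega>0$ and $s>1$. Suppose that the coefficients $W_n$ are real and that $|W_n|\le C\langle n\rangle^{-s_0}$ for some $C,s_0>0$, as is the case if $W\in H^{s_0}$. Then for all $\mu,\cK>0$ there are a smooth solution of \eqref{NLS} and $T>0$ such that
\[
\|u(0)\|_{H^s}\le\mu,\qquad\|u(T)\|_{H^s}\ge\cK,\qquad\sup_{0\le t\le T}\|u(t)\|_{L^\infty}\le\mu .
\]
\end{theorem}

\begin{remark}
There is no arithmetic condition on $\omega$, no relation between $s$ and $s_0$, and no smallness or symmetry assumption on $W$. To our knowledge the result is new already for $W=0$ and almost every $\omega$, and also for $\omega=1$ and $s_0\le2s$. The statement is false for $s=1$.
\end{remark}

\begin{remark}
Unlike \cite{GG,Giu}, we give no bound for $T$ in terms of $\mu$ and $\cK$. We also do not obtain a single unbounded orbit, as \cite{Chen} does for $\omega=1$, $W=0$. Iterating our construction would require control of a fixed background for all times, which a normal form of finite order does not give. We leave this problem open.
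\end{remark}

\subsection{Plan of the paper}
Section \ref{sec:Lambda} describes the geometry of the modes and Section \ref{sec:NF} the normal form. In Section \ref{sec:toy} we study the finite dimensional model. In Section \ref{sec:approx} we show that the equation follows it if the background is suitably tuned. Section \ref{sec:growth} deduces Theorem \ref{thm:main} from the existence of tuned backgrounds. These are constructed in Section \ref{sec:irr} for $\omega^2\notin\Q$ and in Section \ref{sec:rat} for $\omega^2\in\Q$.

\section{Proof of the main result}

We may assume $s_0\le1$. Put $\alpha=\omega^2$ and $V_n=W_n$. For $n=(x_n,y_n)\in\Z^2$ and $m=(x_m,y_m)$ let
\[
Q(n,m)=x_nx_m+\alpha y_ny_m,\qquad Q(n)=Q(n,n),\qquad\lambda_n=Q(n)+V_n .
\]
We use the equivalent Sobolev norms $\|u\|_\sigma^2=\sum(1+Q(n))^\sigma|u_n|^2$. After multiplying $u$ by $\exp(-2\ii t\sum|u_n|^2)$, the equation becomes $\dot u_n=\ii\partial_{\bar u_n}H$, where $H=H^{(2)}+H^{(4)}$ and
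\begin{equation}\label{H}
H^{(2)}=\sum\lambda_n|u_n|^2,\qquad
H^{(4)}=-\frac12\sum|u_n|^4+\frac12\sum_{\substack{n_1-n_2+n_3-n_4=0\\ n_1\ne n_2,n_4}}u_{n_1}\bar u_{n_2}u_{n_3}\bar u_{n_4}.
\end{equation}
Note that $H^{(4)}$ contains no monomial $|u_n|^2|u_m|^2$ with $n\ne m$. The sequences supported on a subgroup of $\Z^2$ form an invariant subspace. A smooth solution exists and stays smooth as long as its $\ell^1$ norm is bounded.

\smallskip
\noindent\textbf{Notation.} Our constructions depend on a real parameter $N$ which tends to infinity along a sequence. We pass to subsequences freely. The symbols $\lesssim$, $\asymp$, $O$, $o$ refer to this limit, and constants may depend on everything fixed before $N$. We set
\[
\delta=\tfrac1{10}\min\{s-1,1\},\qquad\Theta=N^\delta .
\]
Modes with $y_n=0$ are called \emph{axial}, and the others \emph{transverse}.

\subsection{The set $\Lambda$}\label{sec:Lambda}
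Fix an integer $L\ge1$ and $\tau>0$. A \emph{spiral} is given by $\nu_0\in\C$ with $|\nu_0|=1$ and by $\tau_0,\dots,\tau_{L-1}\in(\tau,2\tau)$, through
\[
\nu_j'=\ii\tau_j\nu_j,\qquad\nu_{j+1}=\nu_j+\nu'_j,\qquad 0\le j<L.
\]
We call it \emph{admissible} if its $2L+1$ points lie off the coordinate axes, the numbers $\Re\nu_j$ are distinct, and any two of its points $\nu,\tilde\nu$ with different labels satisfy
\begin{equation}\label{adm}
\begin{aligned}
\Re(\nu\bar{\tilde\nu})&\ne0&&\text{unless }\{\nu,\tilde\nu\}=\{\nu_j,\nu_j'\}\text{ for some }j,\\
\Re((\nu-\tilde\nu)\bar{\tilde\nu})&\ne0&&\text{unless }\nu=\nu_{j+1},\ \tilde\nu\in\{\nu_j,\nu'_j\}\text{ for some }j.
\end{aligned}
\end{equation}

\begin{lemma}\label{lem:adm}
Admissibility is an open condition. If $\nu_0$ is off the axes, it holds for a dense set of $(\tau_j)$.
\end{lemma}

\begin{proof}
Each condition asks that a rational function of $(\tau_j)$ be nonzero. We check that none of them vanishes identically, by expanding for small $\tau_j$. Let $\sigma_j=\tau_0+\dots+\tau_{j-1}$. Then $\nu_j/\nu_0=1+\ii\sigma_j+\dots$, which settles the conditions on real and imaginary parts. The leading terms of $\Re(\nu_i\bar\nu_j)$, $\Re(\nu_i'\bar\nu_j')$, $\Re(\nu_i'\bar\nu_j)$ are $1$, $\tau_i\tau_j$, $\tau_i(\sigma_j-\sigma_i)$. This gives the first line of \eqref{adm}.

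The second line says $\Re(\nu/\tilde\nu)\ne1$. To leading order, $\Re(\nu'_i/\nu_j)=0$, $\Re(\nu_i'/\nu_j')=\tau_i/\tau_j$ and $\Re(\nu_i/\nu_j')=(\sigma_i-\sigma_j)/\tau_j$. The last is identically $1$ only for $i=j+1$. Finally $|\nu_i/\nu_j|<1$ for $i<j$, and $\Re(\nu_i/\nu_j)=1-\sum_{j\le a<b<i}\tau_a\tau_b+\dots$ for $i\ge j+2$.
\end{proof}

Given a finite set $S\subset\Z^2$, let $(e_\ell)_{\ell\in S}$ be the standard basis of $\Z^S$. For $k\in\Z^S$ put
\[
|k|=\sum|k_\ell|,\qquad\pi(k)=\sum k_\ell\,\ell,\qquad E(k)=\sum k_\ell Q(\ell).
\]
We call $\sum k_\ell$ the \emph{charge} of $k$. In what follows $r\ge6$ is a fixed even integer, which will be the order of the normal form.

\begin{definition}\label{def:conf}
A \emph{configuration} consists of an admissible spiral and, for each $N$, of the following: a subgroup $\cL\subset\Z\times\tq\Z$ with $\tq\to\infty$; a set $S\subset\cL$ of fixed cardinality; a set $\Lambda=\{n_0,\dots,n_L,d_0,\dots,d_{L-1}\}\subset\cL$; and points $c_0,\dots,c_{L-1}\in S\cup\{0\}$. We require:
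\begin{itemize}
\item[(C1)] $(x_n+\ii\omega y_n)/N$ tends to $\nu_j$ for $n=n_j$ and to $\nu'_j$ for $n=d_j$;
\item[(C2)] $n_j+d_j=n_{j+1}+c_j$, $\ Q(n_j-c_j,d_j-c_j)=O(\Theta)$, and $|\ell|\lesssim\Theta$ for $\ell\in S$;
\item[(C3)] if $n\in\Lambda$, then $(x_n,0)\notin\cL$, and $|Q(n,\pi(k))|\gtrsim N$ whenever $|k|\le r+1$ and $\pi(k)\ne0$.
\end{itemize}
\end{definition}

The background will be supported on $S$. The next lemma prevents resonances among its modes. In it we identify $x\in\Z$ with $(x,0)$.

\begin{lemma}\label{lem:gen}
Given $J$ and $r$, there are an odd integer $M$ and a residue class in $(\Z/M\Z)^{2J}$ with the following property. For all $(\ell_j,f_j)_{0\le j<J}$ in this class, the integers $\ell_j$, $f_j$, $f_j'=\ell_j+f_j$ are distinct and nonzero. If $S$ is the set they form and $|k|\le r$, then:
\begin{itemize}
\item[(G0)] $E(k)=0$ only if $k=0$, and $\pi(k)=0$ only if $k$ is an integer combination of the vectors $k^j=e_{\ell_j}+e_{f_j}-e_{f_j'}$;
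\item[(G1)] if $k$ has charge $1$ and $E(k)=\pi(k)^2$, then $k=e_\ell$ for some $\ell\in S$;
\item[(G2)] if $k$ has charge $2$, $\pi(k)=x+x'$ and $E(k)=x^2+x'^2$ with $x,x'\in\Z$, then $x,x'\in S$ and $k=e_x+e_{x'}$.
\end{itemize}
\end{lemma}

\begin{proof}
First regard $\ell_j,f_j$ as indeterminates. Then
\[
\pi(k)=\sum A_j\ell_j+B_jf_j,\qquad E(k)=\sum A_j\ell_j^2+2k_{f_j'}\ell_jf_j+B_jf_j^2,
\]
where $A_j=k_{\ell_j}+k_{f'_j}$ and $B_j=k_{f_j}+k_{f_j'}$. So $k\mapsto E(k)$ is injective, and (G0) holds for these polynomials.

Suppose that $\pi(k)=x+x'$ and $E(k)=x^2+x'^2$ for two rational linear forms $x,x'$. The coefficients $\theta,\theta'$ of any one variable in $x,x'$ satisfy $\theta+\theta'=\theta^2+\theta'^2\in\Z$. Since $(\theta+\theta')^2\le2(\theta^2+\theta'^2)$, this integer is $0$, $1$ or $2$, and $\theta,\theta'\in\{0,1\}$. As $E(k)$ has no cross terms between different $j$, each of $x,x'$ involves at most one $j$. Hence $x,x'\in S\cup\{0\}$, and by injectivity $k=e_x+e_{x'}$, with the convention $e_0=0$. Taking $x'=0$ gives (G1) for polynomials. We also see that, for $k$ of charge $2$ not of the form $e_x+e_{x'}$ with $x,x'\in S$, the form $2E(k)-\pi(k)^2$ is not the square of a rational linear form.

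Such a quadratic form takes a non-square value at some integer point, as one sees by diagonalizing it over $\Q$. A non-square is a quadratic non-residue modulo infinitely many primes. Similarly, a nonzero polynomial has a value which is nonzero modulo all large primes. We have finitely many polynomials which must be nonzero or non-square. Assign a different odd prime to each, and apply the Chinese remainder theorem. This proves the lemma, because the equations in (G2) give $2E(k)-\pi(k)^2=(x-x')^2$ and determine $\{x,x'\}$.
\end{proof}

\subsection{Normal form}\label{sec:NF}
All polynomials below are real valued sums of monomials $u_{n_1}\bar u_{n_2}\cdots u_{n_{2d-1}}\bar u_{n_{2d}}$ with indices in a given subgroup and $n_1-n_2+\dots-n_{2d}=0$. The \emph{divisor} of such a monomial is
\[
\cD=Q(n_1)-Q(n_2)+\dots-Q(n_{2d}).
\]
We write $\bral P\brar$ for the supremum of the moduli of the coefficients of $P$, and $X_P$ for its vector field. We put $\tG=2r\sup|V_n|+1$ and
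\[
\varrho_n=1+N^{-s-1}Q(n),\qquad\|u\|_*^2=\sum\varrho_n^2|u_n|^2,\qquad\|u\|_X=\|u\|_{\ell^1}+\|u\|_* .
\]
Let $\|\cdot\|$ be any of the norms $\|\cdot\|_{\ell^1}$, $\|\cdot\|_*$, $\|\cdot\|_\sigma$ with $\sigma\ge0$. For $P$ homogeneous of degree $2d$, Young's inequality gives
\begin{equation}\label{young}
\|X_P(u)\|\lesssim\bral P\brar\,\|u\|_{\ell^1}^{2d-2}\|u\| .
\end{equation}
Also $\bral\{P,P'\}\brar\lesssim\bral P\brar\bral P'\brar$, since the contracted index is determined by the others.

\begin{lemma}\label{lem:NF}
Let $P$ have monomials of degrees between $4$ and $r$, with $\bral P\brar\lesssim1$. Let $K\ge\tG$, and let $P^{<K}$ be the part of $P$ with $|\cD|<K$. There is a symplectic map $\Gamma$, defined on a ball of $\ell^1$ independent of $N$, such that
\[
(H^{(2)}+P)\circ\Gamma=H^{(2)}+P^{<K}+\tilde P+R .
\]
Here $\bral\tilde P\brar\lesssim K^{-1}$, the monomials of $\tilde P$ have degrees between $6$ and $r$ and satisfy $|\cD|<\tG$, and for $\|u\|_X$ small
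\begin{equation}\label{NFest}
\|X_R(u)\|_X\lesssim\|u\|_X^{r+1},\qquad\|\Gamma^{\pm1}(u)-u\|\lesssim\|u\|_{\ell^1}^2\|u\| .
\end{equation}
If every monomial of $P$ with $|\cD|\ge\tG$ has at least two transverse factors, then so has every monomial of $\tilde P$.
\end{lemma}

\begin{proof}
The bracket with $H^{(2)}$ multiplies a monomial by $\pm\ii(\cD+V_{n_1}-\dots-V_{n_{2d}})$. This has modulus at least $|\cD|/2$ if $|\cD|\ge\tG$. We treat the degrees $4,6,\dots,r$ in turn. At degree $2d$ the Hamiltonian is the degree $2d$ part of $P$ plus new terms with coefficients $O(K^{-1})$. We remove the monomials of $P$ with $|\cD|\ge K$, and the new ones with $|\cD|\ge\tG$, by the time one flow of a polynomial $\chi_{2d}$ with $\bral\chi_{2d}\brar\lesssim K^{-1}$.

The bracket $\{\chi_{2d},H^{(2)}\}$ has bounded coefficients. Every other term of the Lie series has higher degree, and it is a bracket of $\chi_{2d}$ with a polynomial with bounded coefficients. So it has coefficients $O(K^{-1})$. The bounds \eqref{NFest} follow from \eqref{young} and Taylor's formula. For the last claim, no monomial has exactly one transverse factor. Hence having at least two is preserved under brackets with any polynomial.
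\end{proof}

Given a configuration, we split a sequence on $\cL$ as $u=(z,\zeta,w)$, with $z$ supported on $S$, $\zeta$ on $\Lambda$, and $w$ on the rest of $\cL$. We put $I_\ell=|z_\ell|^2$ and $z^k=\prod_{k_\ell>0}z_\ell^{k_\ell}\prod_{k_\ell<0}\bar z_\ell^{-k_\ell}$.

\begin{definition}\label{def:NF}
A \emph{normal form} of a configuration is a symplectic map $\Gamma$ with $H\circ\Gamma=H^{(2)}+Z+R$, such that \eqref{NFest} holds, $\bral Z\brar\lesssim1$, and the monomials of $Z$ have degrees between $4$ and $r$ and satisfy $|\cD|\le N^{1/2}$. We also require that, up to factors $I_\ell$, $Z$ contain no monomial of the forms
\begin{equation}\label{forbidden}
z^k\ (k\ne0),\qquad z^k|\zeta_n|^2\ (k\ne0),\qquad z^k\bar w_m,\qquad z^k|\zeta_n|^2\bar w_m,\qquad z^k\bar w_m\bar w_{m'}.
\end{equation}
\end{definition}

\begin{lemma}\label{lem:structure}
For a normal form and $N$ large,
\begin{equation}\label{structure}
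\begin{aligned}
H^{(2)}+Z={}&H_0(I)+\sum_{n\in\Lambda}\Omega_n(I)|\zeta_n|^2+\big\langle(A(z)+A_1(z,\zeta))w,w\big\rangle\\
&+2\Re\sum_{j<L}F_j(z)\,\zeta_{n_j}\zeta_{d_j}\bar\zeta_{n_{j+1}}+Z_{\rm dec}+Z_3+Z_4 .
\end{aligned}
\end{equation}
Here $A$ and $A_1$ are Hermitian, $A_1$ is real linear in $\zeta$, $Z_3$ is cubic in $w$, and $Z_4$ has degree at least four in $(\zeta,w)$. The \emph{decay terms} are
\[
Z_{\rm dec}=2\Re\sum C_{k,n,m}(I)\,z^k\zeta_n\bar w_m\bar w_{m'},\qquad m+m'=n+\pi(k).
\]
In each of them $|m|,|m'|\lesssim N$. If moreover $\pi(k)=(x,0)$, then $m,m'$ are transverse and
\begin{equation}\label{far}
|x_m-x|\gtrsim\tq,\qquad|x_{m'}-x|\gtrsim\tq .
\end{equation}
\end{lemma}

\begin{proof}
We list the monomials of degree at most three in $(\zeta,w)$, up to conjugation and factors $I_\ell$. Write $\pi=\pi(k)$, and note that $|\pi|\lesssim\Theta$ and $|E(k)|\lesssim\Theta^2$. The monomials without $\zeta$ are as claimed, by \eqref{forbidden}. Consider those with a factor $\zeta_n$. If no factor from $(\zeta,w)$ is conjugated, then $\cD\gtrsim N^2$, which is excluded. The monomials $z^k\zeta_nw_m\bar w_{m'}$ form $A_1$. Four types remain. In the first two, $u_m$ is a component of $\zeta$ or of $w$.

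\emph{Type $z^k\zeta_n\bar u_m$.} Here $\cD=-2Q(n,\pi)+O(\Theta^2)$. By (C3), $\pi=0$ and $m=n$. Then $k=0$ by \eqref{forbidden}.

\emph{Type $\bar z^k\zeta_n\zeta_{n'}\bar u_m$.} Here $\cD=-2Q(n-\pi,n'-\pi)+O(\Theta^2)$. By (C1) and \eqref{adm}, $\{n,n'\}=\{n_j,d_j\}$ for some $j$. Then (C2) gives $\cD=2Q(\pi-c_j,n_{j+1})+O(\Theta^2)$. By (C3), $\pi=c_j$ and $m=n_{j+1}$. These monomials form the sum containing $F_j$.

\emph{Type $z^k\zeta_n\bar\zeta_{n'}\bar w_m$.} By \eqref{forbidden}, $n\ne n'$. Here $\cD=2Q(n-n',n'-\pi)+O(\Theta^2)$. So \eqref{adm} gives $n=n_{j+1}$ and $\{n',n''\}=\{n_j,d_j\}$ for some $j$ and $n''$. Then $\cD=2Q(n'',c_j-\pi)+O(\Theta^2)$. Hence $\pi=c_j$ and $m=n''\in\Lambda$, which is impossible.

\emph{Type $z^k\zeta_n\bar w_m\bar w_{m'}$.} These are the decay terms. We have $Q(m)+Q(m')\lesssim N^2$. If $\pi=(x,0)$, then
\[
\cD=2(x_m-x)(x_{m'}-x)+2\alpha y_my_{m'}+O(\Theta^2).
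\]
The numbers $x_m-x$ and $x_{m'}-x$ have sum $x_n-x$, and $y_m+y_{m'}=y_n$. Both sums have modulus $\asymp N$. If $y_my_{m'}\ne0$, then $|y_my_{m'}|\gtrsim\tq N$, and \eqref{far} follows. If $y_my_{m'}=0$, then $|(x_m-x)(x_{m'}-x)|\lesssim N^{1/2}$. So one factor vanishes, say $x_m=x$ and $x_{m'}=x_n$. Then $m'=n$ or $m'=(x_n,0)$. The first is not an index of $w$, and the second is not in $\cL$.
\end{proof}

\subsection{Resonant model}\label{sec:toy}
The modes in $\Lambda$ will follow the system
\begin{equation}\label{toy}
\dot b_j=v_{j-1}b_{j-1}-\bar v_jb_{j+1}\quad(0\le j\le L),\qquad\dot v_j=-\bar b_jb_{j+1}\quad(0\le j<L),
\end{equation}
with $v_{-1}=v_L=0$. From now on $(b,v)$ denotes the real solution with $b_0(0)=1$, $b_j(0)=0$ for $j\ge1$, and $v_j(0)=1$ for $0\le j<L$.

\begin{lemma}\label{lem:toy}
We have $\sum b_j^2=1$. If $L$ is large, then $\sum_jj\,b_j(L/4)^2\ge L/30$.
\end{lemma}

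\begin{proof}
Differentiation shows that $\sum b_j^2=1$ and $v_j^2=b_0^2+\dots+b_j^2$ for $j<L$. In particular $|v_j|\le1$. Let $X=\sum jb_j^2$. Then $\dot X=2\sum v_jb_jb_{j+1}$, and
\begin{align*}
\ddot X&=2\sum_{j<L}\big[v_j^2(b_j^2-b_{j+1}^2)-b_j^2b_{j+1}^2\big]\\
&=b_0^4+\sum_{j<L}(b_j^2-b_{j+1}^2)^2-b_L^4-2v_{L-1}^2b_L^2\ \ge\ b_0^4-3b_L^2 .
\end{align*}
Since $|\dot b_0|\le1$, we have $\int_0^1b_0^4\ge1/5$. The function $Y=\sum2^jb_j^2$ satisfies $\dot Y\le\frac32Y$. So $b_L^2\le2^{-L}e^{3L/8}\le e^{-L/4}$ on $[0,L/4]$. For large $L$ it follows that $\dot X\ge1/6$ on $[1,L/4]$. As $X\ge0$, the claim follows.
\end{proof}

\subsection{Approximation argument}\label{sec:approx}
Fix a configuration with a normal form, and actions $I^0\in(0,1)^S$. We write $\Omega_\ell(I)=\partial_{I_\ell}H_0(I)$ for $\ell\in S$ and $k\cdot\Omega=\sum k_\ell\Omega_\ell$. Frequencies without an argument are evaluated at $I^0$. Put $z^0_\ell(t)=\sqrt{I_\ell^0}\,e^{\ii\Omega_\ell t}$.

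\begin{definition}\label{def:tuned}
The configuration is \emph{tuned} if there are $I^0$, $\kappa\in[\Theta^{-1},1]$ and $\beta\in[1,\Theta]$ with the following properties.
\begin{itemize}
\item[(T1)] $I^0_\ell\ge\Theta^{-2}$, $\ \|z^0\|_s\to0$ and $\|z^0\|_{\ell^1}^r\lesssim N^{-4s}$.
\item[(T2)] There are signs $\gamma_j\in\{\pm1\}$ such that, uniformly in $t$, the function
\[
\kappa^{-1}F_j(z^0(t))\,e^{\ii(\Omega_{n_j}+\Omega_{d_j}-\Omega_{n_{j+1}})t}
\]
equals $\gamma_j+o(1)$ plus a bounded number of terms $Ce^{\ii\varphi t}$ with $|C|\lesssim1$ and $|\varphi|\gtrsim1$.
\item[(T3)] There are a set $\cM$ of indices of $w$ and real numbers $\tilde\lambda_m$, $m\in\cM$, such that
\[
\sum_{m\in\cM}|(A(z)w)_m-\tilde\lambda_mw_m|^2\lesssim(\kappa/\beta)^2\|w\|_{\ell^2}^2\qquad\text{whenever }|I-I^0|\le N^{-1}.
\]
Moreover each decay term is either \emph{slow}, meaning $|C_{k,n,m}(I^0)(z^0)^k|\lesssim\kappa$, or \emph{fast}, meaning that $m,m'\in\cM$ and
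\[
|C_{k,n,m}(I^0)(z^0)^k|\lesssim\beta\,|\mathfrak d|,\qquad\mathfrak d:=k\cdot\Omega+\Omega_n-\tilde\lambda_m-\tilde\lambda_{m'}\ne0 .
\]
\end{itemize}
\end{definition}

\begin{proposition}[Approximation argument]\label{prop:approx}
Consider a tuned configuration. Fix $h_0>0$ and put $h=h_0N^{-s}$, $g=\kappa h$, $T=L/(4g)$. Let $u=(z,\zeta,w)$ be the solution of $H\circ\Gamma$ with
\[
z(0)=z^0(0),\quad w(0)=0,\quad\zeta_{n_0}(0)=h,\quad\zeta_{n_j}(0)=0\ (j\ge1),\quad\zeta_{d_j}(0)=-\ii\gamma_jh .
\]
For large $N$ it is defined on $[0,T]$. Moreover $\sup_{[0,T]}\|u\|_X\to0$ and $|\zeta_{n_j}(T)|/h\to|b_j(L/4)|$.
\end{proposition}

\begin{proof}
We work on the largest interval $[0,T_*]\subset[0,T]$ on which
\begin{equation}\label{boot}
|\zeta_n|\le2h,\qquad|I-I^0|\le\Theta^2h^2,\qquad\|w\|_*\le\Theta^2h^2,
\end{equation}
and we improve each of these bounds. Note that $T\lesssim\Theta/h$. By Cauchy--Schwarz and the choice of $\delta$,
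\begin{equation}\label{wl1}
\|w\|_{\ell^1}\lesssim N^{(s+1)/2}\|w\|_*\lesssim\Theta^2N^{(1-s)/2}h=o(g).
\end{equation}
Hence $\|(\zeta,w)\|_X\lesssim h$ and $\|u\|_X\lesssim\|z^0\|_{\ell^1}+h\to0$. By (T1) and \eqref{NFest}, the vector field of $Z_4+R$ is $O(h^3)$ in $\|\cdot\|_X$.

\smallskip
\noindent\textbf{The background.} The first two terms of \eqref{structure} do not change $I$. The others contribute $O(\|w\|_{\ell^2}^2+h^3)=O(h^3)$ to $\dot z$. Therefore
\begin{equation}\label{back}
|I-I^0|\lesssim\Theta h^2,\qquad\dot z_\ell-\ii\Omega_\ell z_\ell=O(\Theta^2h^2),\qquad|z-z^0|\lesssim\Theta^3h=o(\kappa).
\end{equation}

\smallskip
\noindent\textbf{The modes in $\Lambda$.} Put $\zeta_n(t)=he^{\ii\Omega_nt}\tilde\zeta_n(gt)$. In the equation for $\zeta_n$, we replace $\Omega_n(I)$ by $\Omega_n$ and $F_j(z)$ by $F_j(z^0)$. We also drop the terms which come from $A_1$, $Z_{\rm dec}$, $Z_4$ and $R$. By \eqref{boot} and \eqref{back} the error is $o(gh)$. So, in the time $\theta=gt$ and up to an error $o(1)$, $\tilde\zeta$ solves the equations of the Hamiltonian
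\[
2\Re\sum_j\tilde\gamma_j(\theta)\,\tilde\zeta_{n_j}\tilde\zeta_{d_j}\bar{\tilde\zeta}_{n_{j+1}},
\]
where $\tilde\gamma_j$ is the function in (T2). For any coefficients, this Hamiltonian conserves $\sum_j|\tilde\zeta_{n_j}|^2$ and $|\tilde\zeta_{d_j}|^2+\sum_{i>j}|\tilde\zeta_{n_i}|^2$. Thus $|\zeta_n|\le(1+o(1))h$. We also record that $\dot\zeta_n-\ii\Omega_n\zeta_n=O(h^2)$.

\smallskip
\noindent\textbf{The other modes.} We compute the derivative of $\|w\|_*^2$. A Hermitian matrix $B$ contributes at most a constant times
\[
\sum|B_{mm'}||\varrho_m^2-\varrho_{m'}^2||w_m||w_{m'}|\lesssim N^{-s-1}\sum|B_{mm'}||Q(m)-Q(m')|\,\varrho_m|w_m|\,\varrho_{m'}|w_{m'}| .
\]
The matrices $A$ and $A_1$ have a bounded number of nonzero entries in each row and column. The off-diagonal entries of $A$ are $O(1)$ and occur only for $|Q(m)-Q(m')|\lesssim N^{1/2}$. The entries of $A_1$ are $O(h)$ and occur only for $|Q(m)-Q(m')|\lesssim N^2$. So together they contribute
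\[
O(N^{-s-1/2}+hN^{1-s})\|w\|_*^2=o(g)\|w\|_*^2 .
\]
By \eqref{wl1}, $Z_3$ also contributes $o(g)\|w\|_*^2$.

In the decay terms $\varrho_m,\varrho_{m'}\asymp1$, and for given $k,n$ the index $m$ determines $m'$. Replacing $C_{k,n,m}(I)$ by $C_{k,n,m}(I^0)$ costs $o(g)\|w\|_*^2$. The slow terms contribute $O(g)\|w\|_*^2$. Hence
\[
\frac{d}{dt}\|w\|_*^2=2\Re\sum_{\rm fast}\ii(\varrho_m^2+\varrho_{m'}^2)C_{k,n,m}(I^0)z^k\zeta_n\bar w_m\bar w_{m'}+O\big(g\|w\|_*^2+h^3\|w\|_*\big).
\]
To remove the sum, define
\[
\mathcal W=2\Re\sum_{\rm fast}(\varrho_m^2+\varrho_{m'}^2)\frac{C_{k,n,m}(I^0)}{\mathfrak d}z^k\zeta_n\bar w_m\bar w_{m'} .
\]
Then $|\mathcal W|\lesssim\beta h\|w\|_*^2=o(1)\|w\|_*^2$. If $z_\ell,\zeta_n,w_m$ rotated exactly with the frequencies $\Omega_\ell,\Omega_n,\tilde\lambda_m$, then $\dot{\mathcal W}$ would equal the sum in question. The deviations from this motion are as follows.
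\begin{itemize}
\item For $\dot z_\ell$ the deviation is $O(\Theta^3h^2|z_\ell|)$, by (T1) and \eqref{back}.
\item For $\dot\zeta_n$ it is $O(h^2)$.
\item For $\dot w$ it is $O((\kappa/\beta+h)\|w\|_*+h^3)$ in $\ell^2(\cM)$, by (T3) and \eqref{wl1}.
\end{itemize}
They change $\dot{\mathcal W}$ by $O(g\|w\|_*^2+h^3\|w\|_*)$. So $\mathcal E=\|w\|_*^2-\mathcal W$ satisfies $\dot{\mathcal E}\lesssim g\mathcal E+h^3\mathcal E^{1/2}$ and $\mathcal E(0)=0$. Since $gT=L/4$, Gronwall's lemma gives $\|w\|_*\lesssim h^3/g\le\Theta h^2$.

\smallskip
All three bounds in \eqref{boot} are improved, so $T_*=T$. On $[0,L/4]$ the functions $\tilde\zeta$ are uniformly Lipschitz. By (T2), the $\tilde\gamma_j$ are bounded and converge weakly to $\gamma_j$, because $g\to0$. So every uniform limit of $(\tilde\zeta_{n_j},\ii\gamma_j\tilde\zeta_{d_j})$ solves \eqref{toy} with the initial data of $(b,v)$. By uniqueness it equals $(b,v)$.
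\end{proof}

\subsection{Growth of Sobolev norms for NLS solutions}\label{sec:growth}
The following proposition is proved in the next two sections.

\begin{proposition}\label{prop:exist}
For all $L\ge1$ and $\tau>0$ there are $r$ and a configuration which has a normal form and is tuned.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:main}]
It suffices to use the norm $\|\cdot\|_s$. Let $h_0=\mu/2$, and choose $\mathtt K>0$ with $h_0^2e^{s\mathtt K/30}>2\cK^2$. Put $L=\lceil\mathtt K/\tau^2\rceil$. For every spiral,
\[
\sum_j|\nu_j'|^{2s}\le L(2\tau)^{2s}(1+4\tau^2)^{sL}.
\]
The right side tends to $0$ with $\tau$, since $s>1$. By Lemma \ref{lem:toy} and Jensen's inequality,
\[
\sum_jb_j(L/4)^2|\nu_j|^{2s}\ge\sum_jb_j(L/4)^2(1+\tau^2)^{sj}\ge(1+\tau^2)^{sL/30}.
\]
The right side tends to $e^{s\mathtt K/30}$. Fix $\tau$ so small that the first sum is less than $1$ and the second is larger than $\cK^2/h_0^2$.

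Apply Propositions \ref{prop:exist} and \ref{prop:approx}. By (C1) and (T1), for large $N$ we have $\|u(0)\|_s^2\le2h_0^2=\mu^2/2$, and $\liminf\|u(T)\|_s>\cK$. By \eqref{NFest}, $\Gamma(u)$ is a smooth solution of \eqref{H} with $\|\Gamma(u(t))\|_s=(1+o(1))\|u(t)\|_s$. Its $\ell^1$ norm, and so its $L^\infty$ norm, tends to $0$ uniformly on $[0,T]$. For large $N$ it has all the required properties.
\end{proof}

\subsection{Proof of Proposition \ref{prop:exist} for irrational $\omega^2$}\label{sec:irr}
Here the background is axial and $c_j=0$. The $j$-th step is driven by the harmonic $z^{k^j}$ of the zero Fourier mode. We need two arithmetic lemmas.

\begin{lemma}\label{lem:dioph}
Let $\alpha\notin\Q$ and fix $\tA\ge1$. Let $\tB$ be a sufficiently large denominator of a convergent of $\alpha$. There are $\td\in\{1,2\}$ and positive integers $p,q$ with $17\nmid p$ and $\tB^{\tA}\le q\lesssim\tB^{10\tA}$, such that $\varepsilon=\alpha q^2-\td p^2$ satisfies $|\varepsilon|\lesssim1$ and
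\begin{equation}\label{minor}
|\varepsilon-\mathtt a/\mathtt b|\le\mathtt b^{-2}\qquad\text{for a reduced fraction with }\ \tB^{1/8}<\mathtt b\le\tB^3 .
\end{equation}
\end{lemma}

\begin{proof}
Let $Y=\tB^\tA$. One of the irrational numbers $\omega/\sqrt\td$, $\td=1,2$, has a convergent $p_i/q_i$ with $Y\le q_i\le Y^{10}$. Otherwise both would lie within $Y^{-10}$ of fractions with denominators below $Y$. Their quotient $\sqrt2$ would then lie within $O(Y^{-10})$ of a fraction with denominator $O(Y^2)$, which is impossible.

For $m=0,1,2,3$ put $(p,q)=(p_i+mp_{i-1},q_i+mq_{i-1})$. The corresponding values $\varepsilon(m)$ are $O(1)$. Since $p_i$ and $p_{i-1}$ are coprime, at least three values of $m$ give $17\nmid p$. Write $\varepsilon(m)=\varepsilon_0+2\varepsilon_1m+\varepsilon_2m^2$. The identity $|p_iq_{i-1}-p_{i-1}q_i|=1$ gives $\varepsilon_1^2-\varepsilon_0\varepsilon_2=\alpha\td$.

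By Dirichlet's theorem, each of our three values lies within $(\mathtt b\tB^3)^{-1}$ of a reduced fraction $\mathtt a/\mathtt b$ with $\mathtt b\le\tB^3$. Suppose $\mathtt b\le\tB^{1/8}$ in all three cases. By interpolation, $\alpha$ then lies within $O(\tB^{-3})$ of a fraction with denominator $O(\tB^{3/4})$. But every fraction with denominator less than $\tB$ is at distance at least $\tB^{-2}/2$ from $\alpha$. So one of the three values satisfies \eqref{minor}.
\end{proof}

We put $\tT=\mathtt b^2$, so that $\tB^{1/4}\le\tT\le\tB^6$. Note that $|\varepsilon|\gtrsim\tT^{-1/2}$.

\begin{lemma}\label{lem:weyl}
There is $c=c(L)>0$ with the following property. Let $P_0,\dots,P_{L-1}$ be fixed rational polynomials of degree at most $2L$, linearly independent modulo constants. If $\tT$ is large, then for every $\theta\in\R^L$ there is an integer $t\in(\tT,2\tT]$ with $\operatorname{dist}(\varepsilon P_j(t)-\theta_j,\Z)\le\tT^{-c}$ for all $j$.
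\end{lemma}

\begin{proof}
Let $m\in\Z^L$ with $0<|m|\lesssim\tT^{1/16}$. The polynomial $\phi=\varepsilon\sum m_jP_j$ has degree $d\ge1$. Its leading coefficient is $\vartheta=\varepsilon u/v$, with integers $0<|u|\lesssim\tT^{1/16}$ and $0<v\lesssim1$. Choose a reduced fraction $a'/b'$ with $b'\le\tT^{3/4}$ and $|\vartheta-a'/b'|\le(b'\tT^{3/4})^{-1}$. If $b'\le\tT^{1/8}$, then $va'/(ub')\ne\mathtt a/\mathtt b$, and \eqref{minor} gives
\[
\frac1{\mathtt b|u|b'}\le\frac1\tT+\frac v{|u|b'\tT^{3/4}} .
\]
This is false for large $\tT$. So $b'>\tT^{1/8}$. Weyl's inequality \cite[Lemma 2.4]{Vau} states that if $|\vartheta-a'/b'|\le b'^{-2}$ with $a',b'$ coprime, then for every $\epsilon>0$
\[
\Big|\sum_{\tT<t\le2\tT}e^{2\pi\ii\phi(t)}\Big|\lesssim_{d,\epsilon}\tT^{1+\epsilon}\big(b'^{-1}+\tT^{-1}+b'\tT^{-d}\big)^{2^{1-d}} .
\]
Thus these sums are $O(\tT^{1-c_0})$ with $c_0=c_0(L)>0$. The Erd\H os--Tur\'an--Koksma inequality \cite[Theorem 1.21]{DT} bounds the discrepancy of a sequence in $\R^L/\Z^L$ by a constant times $\mathtt H^{-1}+(\log\mathtt H)^L\mathtt S$, where $\mathtt S$ is the largest normalized exponential sum with $0<|m|_\infty\le\mathtt H$. With $\mathtt H=\tT^{1/16}$, we see that every cube of side $\tT^{-c}$ contains one of our points if $cL<\min\{c_0,1/16\}$.
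\end{proof}

\noindent\textbf{Choice of constants.} Put $c_1=\frac12\min\{c,s_0\}$ and $\tA=1+60L(s+1)/\delta$. Let $\tB\to\infty$, with $\td$ constant along the sequence, and put
\[
\eta=\tT^{-c_1},\qquad a=\tT^{-2L(s+1)} .
\]
We shall have $N\asymp q\tT^L$. Hence $\tT^{10L(s+1)}\le\Theta$ and $N\lesssim\tB^{10\tA+6L}$. So we can fix $r$, depending only on $L,s,s_0$, with $\eta^{r/2}\lesssim N^{-4s}$. Then fix an integer $\tD$ with $\tD^2\ge\tG$. Finally fix $M$ and integers $\ell_0,\dots,\ell_{L-1}$ in the class given by Lemma \ref{lem:gen} with $J=L$.

\smallskip
\noindent\textbf{The set $\Lambda$.} Let $\iota=\ii\sqrt\td$. For $\xi\in\Q(\iota)$ write $\xi=X(\xi)+Y(\xi)\iota$. Let $\varpi=4+\iota$ if $\td=1$, and $\varpi=3+2\iota$ if $\td=2$. In both cases $|\varpi|^2=17$, and the ideal $\varpi\Z[\iota]$ is given by a congruence $X\equiv\mathtt eY\pmod{17}$ with $17\nmid\mathtt e$.

By Lemma \ref{lem:adm} there are positive integers $\mathtt u_j\equiv\mathtt v\equiv1\pmod{17}$ such that the spiral with $\nu_0=\varpi/|\varpi|$ and $\tau_j=\sqrt\td\,\mathtt u_j/\mathtt v$ is admissible. For $\ttt=1+17t$ with $t\in(\tT,2\tT]$ define
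\[
\xi_j=\varpi\,(\mathtt v\ttt)^{L-j}\prod_{i<j}\big(\mathtt v\ttt+\mathtt u_i(\ttt+1)\iota\big),\qquad\xi_j'=\xi_{j+1}-\xi_j=\frac{\mathtt u_j(\ttt+1)\iota}{\mathtt v\ttt}\,\xi_j .
\]
Let $n_j$ and $d_j$ be the images of $\xi_j$ and $\xi_j'$ under $\xi\mapsto\tD(pX(\xi),qY(\xi))$. Put $\tq=\tD q$, $N=\tD p|\xi_0|$ and
\[
\cL=\{(\tD x,\tq y):x\equiv p\mathtt ey\pmod{17}\}.
\]
Since $\omega q/p\to\sqrt\td$, (C1) holds. Modulo $17$, the factors multiplying $\varpi$ in $\xi_j$ and $\xi_j'$ are $1$, $1+2\iota$ and $2\iota$, which are units. So these numbers lie in $\varpi\Z[\iota]$ but not in $17\Z[\iota]$, and therefore $17\nmid X$. Hence $\Lambda\subset\cL$ and $(x_n,0)\notin\cL$ for $n\in\Lambda$.

As $\xi_j$ and $\xi_j'$ are orthogonal,
\[
Q(n_j,d_j)=\tD^2\varepsilon P_j,\qquad P_j:=Y(\xi_j)Y(\xi_j')=\frac{\mathtt u_j(\ttt+1)}{2\mathtt v\ttt}\,Y(\xi_j^2).
\]
Now $\ttt^{-2L}P_j$ is a polynomial in $1+1/\ttt$ of degree exactly $2j+1<2L$, because $Y(\varpi^2)\ne0$. So the $P_j$ are linearly independent polynomials in $\ttt$ which vanish at $\ttt=0$. Hence they are independent modulo constants. By admissibility, $|P_j|\asymp\tT^{2L}$.

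\smallskip
\noindent\textbf{The set $S$.} Let $S$ be the set of Lemma \ref{lem:gen} dilated by $17\tD$, with the $f_j$ still to be chosen in their classes modulo $M$. We keep the labels $\ell_j,f_j,f_j'$ for its points. Then $E(k^j)=-2(17\tD)^2\ell_jf_j$. Apply Lemma \ref{lem:weyl} to the polynomials $P_j/(17^2M\ell_j)$. It lets us choose $t$ and the $f_j$ so that
\begin{equation}\label{coarse}
E(k^j)+V_{\ell_j}+2Q(n_j,d_j)=\eta+O(\tT^{-c})\qquad\text{for all }j.
\end{equation}
Then $|f_j|\asymp|E(k^j)|\asymp\mathtt F:=|\varepsilon|\tT^{2L}$, and $\tT\lesssim\mathtt F\lesssim\tT^{2L}$. With $c_j=0$, conditions (C2) and (C3) hold.

\smallskip
\noindent\textbf{The normal form.} We apply Lemma \ref{lem:NF} twice. First apply it with $K=\tG$ to the restriction of $H$ to the axial modes of $\cL$. Extend the resulting map $\Gamma_1$ by the identity on the transverse modes. Axial divisors lie in $\tD^2\Z$. So, up to order $r$, the nonlinear part of $H\circ\Gamma_1$ is $P=P_{\rm ax}+P_\perp$, where:
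\begin{itemize}
\item $P_{\rm ax}$ is axial and has only monomials with $\cD=0$;
\item $P_\perp$ comes from the monomials of $H^{(4)}$ with a transverse factor, by substituting the components of $\Gamma_1$ for the axial factors.
\end{itemize}
Then apply Lemma \ref{lem:NF} to $P$ with $K=N^{1/2}$. We obtain
\[
Z=P_{\rm ax}+P_\perp^{<K}+\tilde P,\qquad\bral\tilde P\brar\lesssim N^{-1/2},
\]
and all monomials of $\tilde P$ have at least two transverse factors.

We check \eqref{forbidden}. By \eqref{H}, no monomial of $P_\perp$ has $u_n\bar u_n$ as its only transverse factors. So a monomial of $Z$ which is axial, or is $|\zeta_n|^2$ times an axial one, belongs to $P_{\rm ax}$ or $\tilde P$. It therefore has $\cD=0$, and (G0)--(G2) exclude the forms \eqref{forbidden}. The only other case in \eqref{forbidden} is $z^k\bar w_m\bar w_{m'}$ with $m,m'$ transverse. There $|\cD|\gtrsim\tq^2\gg N^{1/2}$.

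Thus we have a normal form. For $|I|\lesssim\eta$ it satisfies
\begin{equation}\label{freq}
\Omega_\ell(I)=\lambda_\ell-I_\ell+O(\eta^2)\quad(\ell\in S),\qquad\Omega_n(I)=\lambda_n+O(N^{-1/2})\quad(n\in\Lambda).
\end{equation}
The derivatives of these two error terms are $O(\eta)$ and $O(N^{-1/2})$ respectively.

\smallskip
\noindent\textbf{Tuning.} Let the $2L$ parameters $(I_{f_j},I_{f_j'})$ range over the box $\mathcal B$ given by
\[
I_{f_j}\in a^2[1,1+\eta],\qquad I_{f_j'}\in a^2\big(E(k^j)/\mathtt F\big)^2[1,1+\eta].
\]
The potential is $O(\tT^{-s_0})=o(\eta)$ at $f_j$, at $f_j'$ and on $\Lambda$. So for $I_{\ell_j}\in[\eta/2,2\eta]$, \eqref{coarse} and \eqref{freq} give
\[
\Psi_j(I):=k^j\cdot\Omega(I)-(\Omega_{n_j}+\Omega_{d_j}-\Omega_{n_{j+1}})(I)=\eta-I_{\ell_j}+o(\eta).
\]
The Jacobian of $\Psi$ with respect to $(I_{\ell_j})$ is $-\mathrm{Id}+o(1)$. Hence the equations $\Psi_j=0$ determine $I_{\ell_j}=\eta(1+o(1))$ as functions on $\mathcal B$ with bounded derivatives. Every action vector obtained in this way satisfies (T1), since $a\,\mathtt F^s\to0$.

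Let $U(z)$ be the zero Fourier mode of $\Gamma_1(z)$, for $z$ supported on $S$. Expand it in the angles of $z$ as $U=\sum_kU_k(I)e^{\ii k\cdot\arg z}$. Only $k$ of charge $1$ with $\pi(k)=0$ occur. By (G0), those with $|k|\le r$ are the $k^j$ and combinations of at least three of them. So the terms with $k\ne k^j$ add up to $O(a^6+\eta^{r/2})$.

The curve $z_\ell=\sqrt{I_\ell}e^{\ii\Omega_\ell(I)t}$ solves the equations of $H^{(2)}+P_{\rm ax}$. Its image under $\Gamma_1$ therefore solves \eqref{H} up to $O(\eta^{r/2})$. Take the coefficient of the harmonic $k^j$ in the equation for the zero mode. The nonlinearity is analytic in $z,\bar z$, with uniform bounds on a fixed ball. Its lowest term with this harmonic is $2z_{\ell_j}z_{f_j}\bar z_{f_j'}$. Hence
\[
\big(k^j\cdot\Omega(I)-\lambda_0\big)U_{k^j}=(2+O(\eta))\big(I_{\ell_j}I_{f_j}I_{f_j'}\big)^{1/2}+O(\eta^{r/2}).
\]
Put $\kappa=4\eta^{1/2}a^2/\mathtt F\ge\Theta^{-1}$ and $\gamma_j=\operatorname{sign}E(k^j)$. Then
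\begin{equation}\label{U}
2U_{k^j}=\kappa(\gamma_j+o(1)),\qquad\text{and the other harmonics of $U$ add up to }o(\kappa).
\end{equation}
By construction, $F_j(z)=2\overline{U(z)}+O(N^{-1/2})$. For $i\ne j$, (G0) gives $|E(k^i-k^j)|\ge\tD^2$, so $|(k^i-k^j)\cdot\Omega|\gtrsim1$. Together with $\Psi_j=0$, this proves (T2).

\smallskip
\noindent\textbf{The decay terms.} Let $\cM$ be the set of all indices $m,m'$ in $Z_{\rm dec}$, and let $\tilde\lambda_m=\lambda_m$. By Lemma \ref{lem:structure}, these indices are transverse and $|x_m|\gtrsim\tq\gtrsim N/\Theta$. For $m\in\cM$, a monomial $z^kw_{m''}\bar w_m$ with $m''\ne m$ has $|\cD|\gtrsim N/\Theta$, so it does not occur. Those with $m''=m$ belong to $\tilde P$. So the first condition in (T3) holds with $\beta=\Theta$.

The three factors $\zeta_n,\bar w_m,\bar w_{m'}$ of a decay term are transverse. If $\pi(k)=0$, then $|C_{k,n,m}(I)z^k|\lesssim|U_k|+N^{-1/2}$, and the term is slow by \eqref{U}.

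Now let $\pi(k)\ne0$. Then $k'=k-\sum k_{\ell_j}k^j$ is nonzero and is supported on the modes $f_j,f_j'$. On the solutions of $\Psi=0$, the quantities $k^j\cdot\Omega$ and $\Omega_n$ have derivatives $O(N^{-1/2})$ with respect to the parameters in $\mathcal B$. So the gradient of $\mathfrak d$ on $\mathcal B$ is $-k'+o(1)$. The sides of $\mathcal B$ have length $\asymp a^2\eta$. Therefore $|\mathfrak d|\le a^2\eta\tT^{-L-1}$ holds on at most a fraction $O(\tT^{-L-1})$ of $\mathcal B$.

Since $\mathfrak d=\cD+O(1)$, only terms with $\cD=O(1)$ matter. There are $O(\tT^L)$ of them. Indeed, $y_m$ takes $O(N/\tq)=O(\tT^L)$ values. For given $k,n,y_m$, the divisor is a quadratic polynomial in $x_m$ with leading coefficient $-2$, so it is $O(1)$ for only $O(1)$ integers $x_m$. Hence at some point of $\mathcal B$ we have $|\mathfrak d|\ge a^2\eta\tT^{-L-1}\ge\Theta^{-1}$ for all decay terms with $\pi(k)\ne0$. With the corresponding $I^0$ these terms are fast, and (T3) holds. \qed

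\subsection{Proof of Proposition \ref{prop:exist} for rational $\omega^2$}\label{sec:rat}
Now the divisors form a discrete set, so they cannot compensate the value of $V$ at a low mode. We take for $c_j$ transverse modes, at which $V$ is small. Their frequencies are tuned by axial modes, which take no part in the chain. The $c_j$ must have different first coordinates in order to be tuned independently. Pell's equation makes this possible.

\smallskip
\noindent\textbf{Choice of constants.} Let $p_i+q_i\sqrt2=(3+2\sqrt2)^i$. Fix an even integer $\tA>1+(s+1)/\delta$, and put
\[
\tq=q_i,\qquad(p,q)=(p_{\tA i},q_{\tA i}),\qquad\eta=\tq^{-s_0/3},\qquad a=\tq^{-s-s_0}.
\]
Then $p^2-1=2q^2$, $\ p\equiv1\pmod4$, $\ 2\tq\mid q$ and $q\asymp\tq^\tA$. We shall have $N\asymp q$, so that $\tq\le a^{-1}\le\Theta$. Fix $r$ with $\eta^{r/2}\lesssim N^{-4s}$.

We use Lemma \ref{lem:gen} with $J=4L$ and keep only the points $\ell_j$. It gives a residue class modulo $M$ for $4L$ integers. We write them as
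\begin{equation}\label{points}
X_j,\qquad X_j+\mathtt u_{j1},\qquad X_j+\mathtt u_{j2},\qquad X_j-\mathtt u_{j3}\qquad(0\le j<L).
\end{equation}
Fix positive odd integers $\mathtt u_{j1},\mathtt u_{j2},\mathtt u_{j3}$ with the required residues. For $\xi=(\xi_{j1},\xi_{j2},\xi_{j3})_j\in(0,\infty)^{3L}$ put
\[
\Phi_j(\xi)=\frac{\xi_{j1}\xi_{j2}}{\mathtt u_{j1}\mathtt u_{j2}}-\Big(\frac{\xi_{j1}}{\mathtt u_{j1}}+\frac{\xi_{j2}}{\mathtt u_{j2}}\Big)\frac{\xi_{j3}}{\mathtt u_{j3}} .
\]
The functions $x$, $y$, $xy/(x+y)$ are linearly independent. So $\Phi$ has a zero $\xi^*$ with rationally independent coordinates. Let $\mathcal C$ be a closed $L$-dimensional cube centred at $\xi^*$, in which only the $\xi_{j3}$ vary. We take it so small that on $\mathcal C$ the coordinates are positive and $k\cdot\xi\ne0$ for all $k\in\Z^{3L}$ with $0<|k|\le r$. The function $\Phi_j$ has opposite strict signs on the two faces of $\mathcal C$ orthogonal to the direction $\xi_{j3}$.

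\smallskip
\noindent\textbf{The configuration.} Take an admissible spiral $(\nu_j^*)$ and a large number $\ttt$. Choose odd integers $X_j=\sqrt2\,\ttt\Re\nu_j^*+O(1)$, $0\le j\le L$, in the required classes for $j<L$. Choose an integer $Y_0=\ttt\,\omega^{-1}\Im\nu_0^*+O(1)$, and define rational numbers $Y_1,\dots,Y_L$ by
\begin{equation}\label{orth}
\tfrac12X_j(X_{j+1}-X_j)+\alpha Y_j(Y_{j+1}-Y_j)=0 .
\end{equation}
After normalization, the points $X_j/\sqrt2+\ii\omega Y_j$ form a spiral which tends to $(\nu^*_j)$ as $\ttt\to\infty$. So it is admissible for large $\ttt$. Let $\tD$ be a large common denominator of the $Y_j$, with $\tD^2\ge\tG$. The numbers $\ttt$ and $\tD$ are fixed below, independently of $N$.

We let $i\to\infty$ through values for which $\tq$ is a multiple of $\tD$ times the denominator of $\alpha$. Such values exist because $3+2\sqrt2$ has finite order modulo any integer. Define
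\begin{gather*}
\cL=\{(\tD x,\tq y):x\equiv y\pmod2\},\qquad c_j=(\tD X_j,\tq),\\
n_j=\Big(\tD X_j\frac{p+1}2,\ \tq+\tD qY_j\Big),\qquad d_j=n_{j+1}-n_j+c_j .
\end{gather*}
Let $S_0$ consist of the $3L$ axial points $(\tD x,0)$, where $x$ runs through the last three entries of \eqref{points}. Put $S=S_0\cup\{c_0,\dots,c_{L-1}\}$. All these points lie in $\cL$. For $n\in\Lambda$ the integer $x_n/\tD$ is odd, so $(x_n,0)\notin\cL$.

Condition (C1) holds with $N=\tD q\,|X_0/\sqrt2+\ii\omega Y_0|$. We have $n_j-c_j=\tD(X_j(p-1)/2,\,qY_j)$. So $p^2-1=2q^2$ and \eqref{orth} give
\[
Q(n_j-c_j,d_j-c_j)=0 .
\]
Finally $\pi(k)=(O(1),\tq y)$ with $y\in\Z$, which gives the rest of (C3).

\smallskip
\noindent\textbf{The normal form.} Apply Lemma \ref{lem:NF} to $H^{(4)}$ with $K=\tG$. All divisors lie in $\tD^2\Z$, so every monomial of $Z$ has $\cD=0$.

Consider a monomial in \eqref{forbidden}. It has at most two indices of $w$, say $(\tD x,\tq y)$ and $(\tD x',\tq y')$. We set absent ones equal to $0$. By momentum conservation, $\sum_jk_{c_j}=y+y'$. So the second coordinates contribute $-\alpha\tq^2(y^2-y+y'^2-y')$ to $\cD$. The contribution of the first coordinates is bounded above by a constant. Hence $y,y'\in\{0,1\}$, and the contribution of the first coordinates vanishes. By (G0)--(G2), either $k=0$ and there is no index of $w$, or these indices have the first coordinates of points of $S$. In the second case, parity shows that they belong to $S$. So \eqref{forbidden} is satisfied.

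The same argument shows that $k=e_{c_j}$ is the only harmonic in $\overline{F_j}$. Thus, for $|I|\lesssim\eta$,
\begin{equation}\label{Fj}
F_j(z)=(2+O(\eta))\,\bar z_{c_j}.
\end{equation}

\smallskip
\noindent\textbf{Tuning.} Put $I_{c_j}=a^2$, and $I=\eta\,\xi$ on $S_0$ with $\xi\in\mathcal C$. We need the terms of degree six in $Z$ which depend only on the quantities $I_n=|u_n|^2$. They come from the bracket of each removed quartic monomial with its conjugate. A removed term $2C\Re(u_{m_1}\bar u_{m_2}u_{m_3}\bar u_{m_4})$ contributes
\[
-\frac{C^2}{\lambda_{m_1}-\lambda_{m_2}+\lambda_{m_3}-\lambda_{m_4}}\big(\partial_{I_{m_1}}-\partial_{I_{m_2}}+\partial_{I_{m_3}}-\partial_{I_{m_4}}\big)\big(I_{m_1}I_{m_2}I_{m_3}I_{m_4}\big).
\]
Let $n\in\Lambda\cup\{c_j\}_j$ and $\ell,\ell'\in S_0$. The quartets with $\{m_1,m_3\}=\{\ell,\ell'\}$ and $m_2=n$ have divisors of size at least of order $\tq^2$. So the coefficient of $I_nI_\ell^2$ is $o(1)$. For $\ell\ne\ell'$, the coefficient of $I_nI_\ell I_{\ell'}$ is
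\[
\frac4{\lambda_n+\lambda_\ell-\lambda_{\ell'}-\lambda_{n+\ell-\ell'}}+\frac4{\lambda_n+\lambda_{\ell'}-\lambda_\ell-\lambda_{n+\ell'-\ell}}+o(1).
\]
The first denominator is $-2(x_\ell-x_{\ell'})(x_n-x_{\ell'})+O(\sup|V|)$, and the second is analogous. So the coefficient is $o(1)$ for $n\in\Lambda$. For $n=c_j$ it equals
\[
\frac2{(x_{c_j}-x_\ell)(x_{c_j}-x_{\ell'})}+O(\tD^{-4})+o(1).
\]
The potential at $c_j$ and on $\Lambda$ is $o(\eta^2)$, and so is $a^2$. Also $|X_j-X_{j'}|\asymp\ttt$ for $j\ne j'$. Therefore
\[
\Psi_j:=\Omega_{c_j}+\Omega_{n_{j+1}}-\Omega_{n_j}-\Omega_{d_j}=\frac{2\eta^2}{\tD^2}\Big(\Phi_j(\xi)+O(\ttt^{-1})+O(\tD^{-2})+o(1)\Big),
\]
uniformly on $\mathcal C$. The constants in the two $O$ terms do not depend on $\ttt$, $\tD$ or $N$. Fix $\ttt$ large, and then $\tD$ large. For large $N$, the function $\Psi_j$ has opposite signs on the $j$-th pair of faces of $\mathcal C$. By the Poincar\'e--Miranda theorem, all the $\Psi_j$ vanish at some $\xi\in\mathcal C$. This defines $I^0$. Condition (T1) holds, and \eqref{Fj} gives (T2) with $\kappa=2a$ and $\gamma_j=1$.

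\smallskip
\noindent\textbf{The decay terms.} If $k_{c_j}\ne0$ for some $j$, then $|z^k|\lesssim a$ and the term is slow. Let $\cM$ be the set of indices $m,m'$ in the other decay terms, for which $k$ is supported on $S_0$. By Lemma \ref{lem:structure} they are transverse and $|x_m|\gtrsim\tq$.

Let $m\in\cM$, and consider a monomial $z^kw_{m''}\bar w_m$ of $Z$. If $k$ is supported on $S_0$, then $\cD=0$ and $|x_m|\gtrsim\tq$ force $\pi(k)=0$. Then $E(k)=0$, and $k=0$ by (G0). If $k$ is not supported on $S_0$, then $z^k$ has at least two factors, one of them of size $a$. So the corresponding entry of $A$ is $O(a\eta^{1/2})$.

Let $\tilde\lambda_m$ be the value at $I^0$ of the part of $A_{mm}$ with $k=0$. By \eqref{H}, $\tilde\lambda_m=\lambda_m+O(\eta^2)$. The first condition in (T3) now holds with $\beta=\eta^{-1/2}$.

It remains to consider a decay term with $k$ supported on $S_0$. It has $\cD=0$, and $V_n,V_m,V_{m'}=O(\tq^{-s_0})$. Hence
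\[
\mathfrak d=\sum_{\ell\in S_0}k_\ell V_\ell-\eta\,k\cdot\xi+o(\eta).
\]
The first sum does not depend on $N$. Also $k\ne0$, since $k$ has charge $1$, so $|k\cdot\xi|\gtrsim1$ on $\mathcal C$. Whether or not the first sum vanishes, $|\mathfrak d|\gtrsim\eta$. As $|C_{k,n,m}(I^0)(z^0)^k|\lesssim\eta^{1/2}=\beta\eta$, the term is fast. This proves (T3), and completes the proofs of Proposition \ref{prop:exist} and Theorem \ref{thm:main}. \qed

\begin{thebibliography}{99}

\bibitem{BG} D. Bambusi and B. Gr\'ebert, \emph{Birkhoff normal form for partial differential equations with tame modulus}, Duke Math. J. 135 (2006), 507--567.

\bibitem{Bou} J. Bourgain, \emph{Problems in Hamiltonian PDE's}, Geom. Funct. Anal., Special Volume, Part I (2000), 32--56.

\bibitem{Chen} X. Chen, \emph{Infinite cascades for the defocusing cubic nonlinear Schr\"odinger equation on the square torus}, arXiv:2611.24906 (2026).

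\bibitem{CKSTT} J. Colliander, M. Keel, G. Staffilani, H. Takaoka and T. Tao, \emph{Transfer of energy to high frequencies in the cubic defocusing nonlinear Schr\"odinger equation}, Invent. Math. 181 (2010), 39--113.

\bibitem{DT} M. Drmota and R. F. Tichy, \emph{Sequences, discrepancies and applications}, Lecture Notes in Math. 1651, Springer, 1997.

\bibitem{Giu} F. Giuliani, \emph{Sobolev instability in the cubic NLS equation with convolution potentials on irrational tori}, arXiv:2308.13468 (2023).

\bibitem{GG} F. Giuliani and M. Guardia, \emph{Sobolev norms explosion for the cubic NLS on irrational tori}, Nonlinear Anal. 220 (2022), 112865.

\bibitem{Gua} M. Guardia, \emph{Growth of Sobolev norms in the cubic nonlinear Schr\"odinger equation with a convolution potential}, Comm. Math. Phys. 329 (2014), 405--434.

\bibitem{GK} M. Guardia and V. Kaloshin, \emph{Growth of Sobolev norms in the cubic defocusing nonlinear Schr\"odinger equation}, J. Eur. Math. Soc. 17 (2015), 71--149.

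\bibitem{PP} M. Procesi and C. Procesi, \emph{A normal form for the Schr\"odinger equation with analytic non-linearities}, Comm. Math. Phys. 312 (2012), 501--557.

\bibitem{SW} G. Staffilani and B. Wilson, \emph{Stability of the cubic nonlinear Schr\"odinger equation on an irrational torus}, SIAM J. Math. Anal. 52 (2020), 1318--1342.

\bibitem{Vau} R. C. Vaughan, \emph{The Hardy--Littlewood method}, 2nd ed., Cambridge University Press, 1997.

\end{thebibliography}

\end{document}
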